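\documentclass[a4paper]{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\hdim}{dim_{\mathsf{H}}}
\DeclareMathOperator{\pdim}{dim_{\mathsf{P}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subset}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cT}{{\mathcal{T}}}
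\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\begin{document}

\title[Extending segments in Banach spaces]
{Can extending segments raise the dimension in a Banach space?}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Hausdorff dimension, packing dimension, union of line segments,
Kakeya Conjecture, Banach space, dimension reduction.}

\subjclass[2020]{28A78, 42B25, 46B20}

\begin{abstract}
We prove the Line Segment Extension Conjecture of Keleti and the General Kakeya
Conjecture of Keleti and M\'ath\'e in every normed space, of finite or infinite
dimension. That is, replacing segments by full lines never changes the Hausdorff
dimension of their union, and a set that contains a segment in each direction of
a nonempty set $D$ has Hausdorff dimension at least $\hdim D+1$.
Both statements also hold for packing dimension.

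They follow from a covering estimate whose constants depend neither on the norm
nor on the dimension of the space. The main step is to split an arbitrary family
of segments into groups that overlap little and lie close to subspaces of small
dimension.
\end{abstract}

\maketitle

\section{Introduction}

Take a family of segments in a normed space and prolong each of them to a line.
Can the dimension of the union go up?
Keleti \cite{Ke} conjectured that for Hausdorff dimension in $\Rn$ it cannot.
He proved this Line Segment Extension Conjecture in the plane, and showed that its
validity for all $n$ implies the Kakeya Conjecture for packing dimension.
He also asked what happens for packing dimension, and for Minkowski dimension when
the segments are not allowed to be arbitrarily short.
Keleti and M\'ath\'e \cite{KM} showed that the Kakeya Conjecture implies the
Line Segment Extension Conjecture, and that it is equivalent to the following
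General Kakeya Conjecture: if $A\su\Rn$ contains a segment in each direction of a
nonempty set $D$, then $\hdim A\ge\hdim D+1$.
Bushling and Fiedler \cite{BF} proved the packing dimension versions of both
statements in the plane.

The Kakeya Conjecture was proved in $\R^3$ by Wang and Zahl \cite{WZ} in 2025.
In October 2026 OpenAI \cite{OA} announced a proof of the local smoothing
conjecture, based on the quaternionic Monge--Amp\`ere equation (see also
\cite{Wa}). This gives the Kakeya maximal estimate, and hence both conjectures
above, in every $\Rn$.

The ambient dimension does not appear in the conclusion of either conjecture, and
both make sense in any normed space. The Euclidean results do not cover this
case. Their constants grow with $n$, and one cannot simply project to $\Rn$:
Hunt and Kaloshin \cite{HK} found compact sets of finite dimension in Hilbert
space whose Hausdorff dimension drops under every projection of finite rank.
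For a general norm even the passage to Hilbert space fails, and it fails at a
single scale (Example~\ref{ex:linear}).
We show that the two statements are nevertheless true without any assumption on
the space.

\begin{theorem}\label{t:extension}
Let $X$ be a real normed space.
\begin{itemize}
\item[(i)]
A union of segments in $X$ has the same Hausdorff dimension and the same packing
dimension as the union of their lines.
More generally, if $A\su X$ meets each line of a family $\cL$ in a set of
Hausdorff dimension $1$, then $\hdim(\cup\cL)\le\hdim A$ and
$\pdim(\cup\cL)\le\pdim A$.
\item[(ii)]
Let $0<c<R<\infty$. If segments of length at least $c$ are extended to segments
of length at most $R$, then the upper and the lower Minkowski dimension of their
union do not change.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:kakeya}
Let $X$ be a real normed space, let $A\su X$, and let $D$ be a nonempty set of
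unit vectors. Suppose that for every $b\in D$ some line of direction $b$ meets
$A$ in a set of Hausdorff dimension $1$. Then
$$
\hdim A\ge\hdim D+1\qquad\text{and}\qquad\pdim A\ge\pdim D+1.
$$
\end{theorem}

No compactness or measurability is assumed.
Both theorems come from the following estimate at a single scale.

\begin{theorem}\label{t:cover}
For every $\eps>0$ there is $C\ge1$, depending only on $\eps$, with the following
property. Let $X$ be a real normed space, let $\de,\la\in(0,1]$, and let
$E\su X$ be a union of $N$ balls of radius $\de$. Let $\cS$ be the family of all
unit segments that meet $E$ in a set of length at least $\la$, and put
$$
K=C\la^{-C}N^{\eps}.
$$
Then $\cup\cS$ can be covered by at most $KN$ balls of radius $K\de$, and the set
of directions of the segments of $\cS$ can be covered by at most $K\de N$ balls
of radius $K\de$.
\end{theorem}

For a fixed $\Rn$ such statements follow from the Kakeya maximal estimate. What
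is new is that they hold in infinite dimensions, and uniformly over all norms.
The proof rests on a decomposition. We split the segments into groups, each using
its own set of balls, so that the total number of balls hardly grows and the
incidence graph of each group is an expander. On such a group the maximum of a
linear functional is not much larger than its quadratic mean, up to an error of
order $\de$. This forces the group to lie near a subspace whose dimension is
roughly $N^\eps$, and from there a random map takes it to a Euclidean space whose
dimension depends only on $\eps$.

The closest earlier result to this decomposition is due to Ai, Dvir, Saraf and
Wigderson \cite{ADSW}. They showed that a Euclidean configuration with enough
approximately collinear triples, or more generally a stable locally correctable
code, lies near a subspace of low dimension. Here the norm is arbitrary, and
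there is no assumption on how many pairs of points are joined by a segment.

The Euclidean estimate that we need (Lemma~\ref{l:euclid}) is a form of the
Nikodym and Kakeya maximal estimates, and we claim no priority for it. The use of
the quaternionic Monge--Amp\`ere equation in this subject is due to \cite{OA}.
We include a short proof from the theorems of Alesker \cite{Al1,Al2}, so our
results do not depend on the announced ones.

Section~\ref{proofs} contains all the proofs. Section~\ref{examples} contains
examples that mark the limits of the theorems.

\section{Proof of the results}\label{proofs}

\begin{notation}
Balls are closed and segments are nondegenerate.
A \emph{unit segment} is a map $\ell(t)=a+tb$, $t\in[0,1]$, with $\|b\|=1$, or
the image of such a map. We call $b$ its \emph{direction}.
For a set $\cF$ of pairs of vectors let
\begin{align*}
U(\cF)&=\{a+tb\ :\ (a,b)\in\cF,\ 0\le t\le1\},\\
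V(\cF)&=\{tb\ :\ (a,b)\in\cF,\ 1/2\le t\le1\}.
\end{align*}
We say that $\cF$ is \emph{$\la$-covered} by a closed set $E$ if
$\{t\in[0,1]:a+tb\in E\}$ has measure at least $\la$ for every $(a,b)\in\cF$.

The symbol $|\cdot|$ stands for Euclidean norm or Lebesgue measure, and
$\cH^s_\infty$ for Hausdorff content. Minkowski dimensions are defined by
covering numbers. The packing dimension $\pdim A$ is the infimum of those
$\alpha$ for which $A$ is a countable union of sets of upper Minkowski dimension
at most $\alpha$. All dimensions may be infinite.
\end{notation}

We begin with the passage from one scale to dimensions.

\begin{proof}[Proof of Theorems \ref{t:extension} and \ref{t:kakeya}, assuming
Theorem \ref{t:cover}]
Fix $\alpha>1$, and fix $\eps>0$ so small that $\beta=(\alpha+3)\eps<1$.
Let $C$ be the constant of Theorem~\ref{t:cover} and let $s=1-\eps/C$.
We claim that the following holds for all sufficiently small $\de$.

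\begin{itemize}
\item[($*$)] Let $E$ be a union of at most $\de^{-\alpha}$ balls of radius $\de$,
and consider the unit segments $\ell$ with
$\cH^s_\infty(E\cap\ell)\ge\de^{\eps/C}$.
Their union can be covered by $\de^{-\alpha-\beta}$ balls of radius
$\de^{1-\beta}$, and their directions by $\de^{1-\alpha-\beta}$ such balls.
\end{itemize}

Indeed, a maximal $2\de$-separated subset of $E\cap\ell$ has at least
$\de^{\eps/C}(4\de)^{-s}$ points. So if we double the radii, the balls meet
$\ell$ in length at least $\la=\de^{2\eps/C}/4$. Theorem~\ref{t:cover} applies to
the doubled balls with $K\le C4^C\de^{-(\alpha+2)\eps}\le\de^{-\beta}/2$, which
gives ($*$).

Let $\cS$ be the family of unit segments $\ell$ with $\hdim(A\cap\ell)>s$, and
let $D'$ be the set of their directions. We show, for $\dim=\hdim$ and for
$\dim=\pdim$, that
\begin{equation}\label{e:dims}
\dim A<\alpha\quad\Longrightarrow\quad
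\dim(\cup\cS)\le\frac{\alpha+\beta}{1-\beta},\qquad
\dim D'\le\frac{\alpha-1+\beta}{1-\beta}.
\end{equation}

Let $\hdim A<\alpha$. By countable stability it is enough to consider the
segments with $\cH^s_\infty(A\cap\ell)>1/j$ for a fixed $j$. For every $k_0$ we
have $A\su\bigcup_{k\ge k_0}E_k$, where $E_k$ is a union of at most $2^{k\alpha}$
balls of radius $2^{-k}$. Take $k_0$ so large that
$\sum_{k\ge k_0}2^{-k\eps/C}<1/j$. Then each of our segments satisfies
$\cH^s_\infty(E_k\cap\ell)\ge2^{-k\eps/C}$ for some $k\ge k_0$. Applying ($*$) to
every $E_k$ and letting $k_0\to\infty$ we get \eqref{e:dims}.

If $\pdim A<\alpha$, write $A=\bigcup_iA_i$, where each $A_i$ has upper Minkowski
dimension less than $\alpha$. For fixed $i$ and $j$, statement ($*$) applies at
all small scales to the segments with $\cH^s_\infty(A_i\cap\ell)>1/j$. It bounds
the upper Minkowski dimensions of their union and of their direction set by the
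numbers in \eqref{e:dims}. These countably many families exhaust $\cS$, so
\eqref{e:dims} holds again.

In Theorem~\ref{t:kakeya} we have $D\su D'$. In Theorem~\ref{t:extension}(i) each
point of $\cup\cL$ lies on a segment of integer length that meets $A$ in
dimension greater than $s$. Rescaling the norm does not change dimensions, so the
first bound in \eqref{e:dims} holds for $\cup\cL$. Letting $\eps\to0$ and then
$\alpha\to\dim A$ proves both statements.

For Theorem~\ref{t:extension}(ii), let $A$ be the union of the original segments.
We may assume that all the extended segments have length $R=1$. They meet $A$ in
sets of $\cH^s_\infty$-content at least $c$. Hence ($*$) applies to all of them
for every small $\de$ such that $A$ can be covered by $\de^{-\alpha}$ balls of
radius $\de$. This proves the claim for both Minkowski dimensions.
\end{proof}

The next two lemmas carry out the dimension reduction. For a finite nonempty set
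$Q\su X$ and a functional $\phi\in X^*$ write
$$
\|\phi\|_Q=\Bigl(\frac1{\#Q}\sum_{p\in Q}\phi(p)^2\Bigr)^{1/2}.
$$

\begin{lemma}\label{l:subspace}
Let $Q$ be a finite nonempty subset of a normed space $X$. Suppose that $H\ge1$,
$\de>0$ and
\begin{equation}\label{e:harnack}
\max_Q|\phi|\le H\bigl(\|\phi\|_Q+\de\|\phi\|\bigr)\qquad(\forall\phi\in X^*).
\end{equation}
Then there is a linear subspace $Y\su X$ of dimension at most $4H^2$ such that
$\dist(p,Y)\le50H^5\de$ for every $p\in Q$.
\end{lemma}

\begin{proof}
Let $r_0=\lfloor4H^2\rfloor+1$ and $\rho=2Hr_0^2\de\le50H^5\de$. Choose
$0\le r\le r_0$, points $p_1,\dots,p_r\in Q$ and functionals
$\phi_1,\dots,\phi_r$ of norm at most $1$ so that
$$
\rho^{-r}\bigl|\det(\phi_i(p_j))_{i,j\le r}\bigr|
$$
is maximal, where the empty determinant is $1$. The maximum exists by weak$^*$
compactness. It is at least $1$, so the determinant is not zero.

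Suppose that $r=r_0$. By maximality and Cramer's rule, the entries of the inverse
matrix have absolute value at most $1/\rho$. So every $\phi=\sum_ic_i\phi_i$
satisfies
$$
\|\phi\|\le\sum_i|c_i|\le r_0^2\rho^{-1}\max_Q|\phi|,
$$
and \eqref{e:harnack} gives $\max_Q|\phi|\le2H\|\phi\|_Q$. The restrictions of
these $\phi$ to $Q$ form a space of dimension $r_0$. If $e_1,\dots,e_{r_0}$ is an
orthonormal basis of it with respect to $\|\cdot\|_Q$, then the last inequality
says that $\sum_ie_i(p)^2\le4H^2$ for all $p\in Q$. Averaging over $p$ we get
$r_0\le4H^2$, a contradiction.

Thus $r<r_0$. Let $Y$ be the span of $p_1,\dots,p_r$. If $p\in Q$,
$\|\phi\|\le1$ and $\phi$ vanishes on $Y$, then adjoining $p$ and $\phi$
multiplies the determinant by $\phi(p)$. Hence $|\phi(p)|\le\rho$, and
$\dist(p,Y)\le\rho$ by the Hahn--Banach theorem.
\end{proof}

\begin{notation}\label{n:marked}
Let $P\su X$ be a set of $N$ points, let $\de,\la\in(0,1]$, and put
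$q=\lceil\la/(20\de)\rceil$. A \emph{marked segment} is a unit segment $\ell$
together with times $t_1<\dots<t_q$ in $[0,1]$ and points $p_1,\dots,p_q\in P$
such that
$$
t_{i+1}-t_i\ge10\de\qquad\text{and}\qquad\|\ell(t_i)-p_i\|\le\de.
$$
The points $p_i$ are distinct, and we call them the \emph{marks} of $\ell$.

For $0<\eta<1/2$ let $m=m(\eta)$ be the least integer with $m\ge1/\eta$ and
$(1-\eta)^m\le\eta$.
\end{notation}

\begin{lemma}\label{l:group}
Suppose that $q\ge8N^\eta$, and let $\cT$ be a finite nonempty family of marked
segments. Then there are nonempty sets $\cC\su\cT$ and $Q\su P$ such that
\begin{itemize}
\item[(i)] $\#Q\le N(\#\cC/\#\cT)^{1-\eta}$;
\item[(ii)] every segment of $\cC$ has at least $N^{-\eta/m}q/2$ marks in $Q$;
\item[(iii)] \eqref{e:harnack} holds with $H=C_\eta\la^{-m}N^{2\eta}$, where
$C_\eta\ge1$ depends only on $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
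We use the familiar principle that a subgraph which maximizes a suitable density
is an expander. For nonempty $\cC\su\cT$ and $Q\su P$ let $I$ be the number of
pairs $(\ell,p)\in\cC\times Q$ such that $p$ is a mark of $\ell$, and let
$\theta=I/(q\,\#\cC)\le1$. Put $\gamma=m/\eta\ge2$, and choose $\cC$ and $Q$ so
that
$$
\Psi(\cC,Q)=\frac{\theta^\gamma(\#\cC)^{1-\eta}}{\#Q}
=\frac{I^\gamma}{q^\gamma(\#\cC)^{\gamma-1+\eta}\,\#Q}
$$
is maximal. Comparison with $\Psi(\cT,P)=(\#\cT)^{1-\eta}/N$ gives (i), and also
\begin{equation}\label{e:theta}
\theta\ge N^{-1/\gamma}=N^{-\eta/m},\qquad\text{so}\qquad\theta q\ge8.
\end{equation}

Suppose that $\ell\in\cC$ has $d$ marks in $Q$. If $\#\cC>1$, then deleting
$\ell$ does not increase $\Psi$, so
$$
1-\frac dI\le\Bigl(1-\frac1{\#\cC}\Bigr)^{(\gamma-1+\eta)/\gamma}
\le\Bigl(1-\frac1{\#\cC}\Bigr)^{1/2}\le1-\frac1{2\,\#\cC}.
$$
Thus $d\ge\theta q/2$, which is also true if $\#\cC=1$. This proves (ii).
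Similarly, suppose that $p\in Q$ is a mark of $d$ segments of $\cC$. Deleting $p$
gives $1-\gamma d/I\le(1-d/I)^\gamma\le1-1/\#Q$. Thus $d\ge I/(\gamma\,\#Q)$,
which is also true if $\#Q=1$.

Now we can state the expansion property. Let $R\su Q$ be nonempty, and let
$\cC_R$ consist of the segments of $\cC$ that have a mark in $R$. Counting the
incidences with $R$ we get $q\,\#\cC_R\ge I\,\#R/(\gamma\,\#Q)$, that is,
$$
\frac{\#\cC_R}{\#\cC}\ge\frac\theta\gamma\cdot\frac{\#R}{\#Q}.
$$
Suppose that $R'\su Q$ contains at least $\theta q/4$ marks of every segment of
$\cC_R$. Then $\Psi(\cC_R,R')\le\Psi(\cC,Q)$ yields
\begin{equation}\label{e:expand}
\frac{\#R'}{\#Q}\ge4^{-\gamma}\Bigl(\frac{\#\cC_R}{\#\cC}\Bigr)^{1-\eta}
\ge c_0\theta\Bigl(\frac{\#R}{\#Q}\Bigr)^{1-\eta},
\qquad c_0=4^{-\gamma}/\gamma.
\end{equation}

To prove (iii), let $\|\phi\|=1$, $h=\max_Q|\phi|$ and $\kappa=\theta\la/300$.
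By \eqref{e:theta} we have $\kappa^{-m}\le(300/\la)^mN^\eta$. So we are done if
$\kappa^mh<\de$. Assume that $\kappa^mh\ge\de$, and put
$$
h_j=\kappa^jh,\qquad Q_j=\{p\in Q:|\phi(p)|\ge h_j\}\qquad(0\le j\le m).
$$

We claim that \eqref{e:expand} applies to $R=Q_j$ and $R'=Q_{j+1}$ for each
$j<m$. Let $\ell\in\cC$ have a mark in $Q_j$, and consider the affine function
$g=\phi\circ\ell$. Since $\de\le\kappa h_j$, we have $|g|\ge h_j/2$ somewhere on
$[0,1]$. If a mark $p_i$ of $\ell$ satisfies $|\phi(p_i)|<h_{j+1}$, then
$|g(t_i)|\le2\kappa h_j\le h_j/4$. If there is such a mark, then $|g'|\ge h_j/4$,
and so the times of all such marks lie in an interval of length $16\kappa$.
Their number is therefore at most
$$
1+\frac{16\kappa}{10\de}\le\frac{\theta q}8+\frac{\theta q}8,
$$
where we used \eqref{e:theta} and $\la/\de\le20q$. As $\ell$ has at least
$\theta q/2$ marks in $Q$, at least $\theta q/4$ of them are in $Q_{j+1}$. This
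proves the claim.

We start from $\#Q_0/\#Q\ge1/N$ and apply \eqref{e:expand} $m$ times. Using
\eqref{e:theta} and the choice of $m$ we obtain
$$
\frac{\#Q_m}{\#Q}\ge(c_0\theta)^{1/\eta}N^{-(1-\eta)^m}
\ge c_0^{1/\eta}N^{-2\eta}.
$$
Hence $\|\phi\|_Q\ge c_0^{1/(2\eta)}N^{-\eta}\kappa^mh$, which gives (iii).
\end{proof}

We turn to the Euclidean estimate. Let $\HH$ denote the quaternions. A smooth
real function $u$ on a domain in $\HH^n$ is called \emph{plurisubharmonic} if
$\zeta\mapsto u(z+\xi\zeta)$ is subharmonic in $\zeta\in\HH=\R^4$ for all
$z,\xi\in\HH^n$. Let $\Hess u=(\partial^2u/\partial\bar z_i\partial z_j)$ be the
quaternionic Hessian, so that $\Hess|z|^2=8\,\mathrm{Id}$. This is a
hyperhermitian matrix, and its Moore determinant, denoted by $\det$, is the
product of its $n$ real eigenvalues. The Moore determinant is a homogeneous
polynomial of degree $n$, and its polarization $\det(M_1,\dots,M_n)$ is called
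the mixed discriminant. We use the following results of Alesker.

\begin{itemize}
\item[(A1)] A smooth $u$ is plurisubharmonic if and only if $\Hess u\ge0$. The
mixed discriminant of nonnegative definite matrices is nonnegative
\cite[Proposition 2.1.6 and Theorem 1.1.15]{Al1}.
\item[(A2)] For smooth compactly supported real functions $u_0,\dots,u_n$, the
integral $\int u_0\det(\Hess u_1,\dots,\Hess u_n)$ is symmetric in
$u_0,\dots,u_n$ \cite[Section 2.1]{Al1}.
\item[(A3)] If $\Omega\su\HH^n$ is an open Euclidean ball and
$f\in C^\infty(\overline\Omega)$ is positive, then there is a plurisubharmonic
$u\in C^\infty(\overline\Omega)$ with $\det\Hess u=f$ in $\Omega$ and $u=0$ on
$\partial\Omega$ \cite[Theorem 0.1.4]{Al2}.
\end{itemize}

One can also check (A2) by the Fourier transform. At frequencies
$\xi_0,\dots,\xi_n\in\HH^n$ with sum zero the symbol is a constant multiple of
$\det(\Xi\Xi^*)$, where $\Xi$ has columns $\xi_1,\dots,\xi_n$, and this does not
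change when a column is replaced by $\xi_0$.

\begin{lemma}\label{l:euclid}
Let $n\ge2$, $0<\de\le1/2$ and $0<\la\le1$. Let $\cF\su\Rn\times\Rn$ be
$\la$-covered by a union $E$ of $N$ Euclidean balls of radius $\de$, and suppose
that $|b|\le1$ for all $(a,b)\in\cF$. Then every $\de$-separated subset of
$U(\cF)$ or of $V(\cF)$ has at most $C_n(\la^{-1}\log^2(1/\de))^nN$ points.
\end{lemma}

\begin{proof}
In this proof constants depend only on $n$, and $L=\log(1/\de)$.
Cover $\Rn$ by unit balls centred at the points of a fine enough lattice, split
$\cF$ according to the position of $a$, and keep for each part only the balls of
$E$ that its segments meet. Each ball is kept a bounded number of times. So,
after a translation, we may assume that $|a|\le1$ on $\cF$ and $E\su B(0,3)$.
Let $F$ be the open $\de$-neighbourhood of $U(\cF)$. We first prove
\begin{equation}\label{e:volume}
|F|\le C(\la^{-1}L^2)^nN\de^n,
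\end{equation}
which implies the statement about $U(\cF)$.

\emph{The potential.}
Write $z\in\HH^n$ as $x+y_1\qi+y_2\qj+w\qk$ with $x,y_1,y_2,w\in\Rn$, and put
$y=(y_1,y_2)$. Let $\Omega=\{|z|<20\}$ and
$$
G_r=\{z:\dist(x,E)\le r\de,\ |y|\le r\de,\ |w|\le r\}.
$$
Take a smooth function $g$ supported in $G_3$ such that $g=-1$ on $G_2$ and
$\Hess g\le C_1\de^{-2}\,\mathrm{Id}$. Since $|G_3|\le CN\de^{3n}$, there is a
smooth $f>0$ on $\overline\Omega$ with $f>(C_1\de^{-2})^n$ on $G_3$ and
\begin{equation}\label{e:mass}
\int_\Omega f\le CN\de^n.
\end{equation}
Let $u$ be given by (A3). Then $u\le0$. We also have $u\le g$. Otherwise $u-g$
has an interior maximum, and there $0\le\Hess u\le\Hess g$. At this point
$f=\det\Hess u$ is at most $(C_1\de^{-2})^n$, and it is zero if the point is not
in $G_3$. This contradicts the choice of $f$. Thus $u\le-1$ on $G_2$.

\emph{Propagation along the segments.}
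Fix $(a,b)\in\cF$ and a point $z_0$ whose coordinates satisfy $|x|\le\de$,
$|y|\le\de$ and $|w|\le1$. The function $v(\zeta)=u(z_0+a+b\zeta)$ is subharmonic
and nonpositive for $|\zeta|\le10$. It is at most $-1$ on the compact set
$$
\Sigma=\{t+\zeta_1\qi+\zeta_2\qj+\zeta_3\qk\ :\ t\in[0,1],\ a+tb\in E,\
\zeta_1^2+\zeta_2^2\le\de^2,\ |\zeta_3|\le1\}.
$$
Let $\mu$ be $\de^{-2}$ times Lebesgue measure on $\Sigma$. Its total mass is at
least $\la$, and it gives mass at most $C\min(r^4\de^{-2},r^2,1)$ to any ball of
radius $r$. Let $\Gamma$ be the Green potential of $\mu$ in $\{|\zeta|<10\}$.
The Green function is at most $C|\zeta-\zeta'|^{-2}$, and it is bounded below by
a positive constant for $|\zeta|,|\zeta'|\le2$. So $\Gamma\le C_2L$ everywhere,
and $\Gamma\ge c\la$ on $[0,1]$. The maximum principle in the complement of
$\Sigma$ gives $v\le-\Gamma/(C_2L)$. Consequently
\begin{equation}\label{e:negative}
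u\le-c\la/L\qquad\text{on}\qquad W=\{z:x\in F,\ |y|\le\de,\ |w|\le1\}.
\end{equation}

\emph{The test function.}
Let $\psi=\log(|y|^2+\de^2)-\log401$, so that $-CL\le\psi\le0$ on $\Omega$.
For a unit vector $\xi\in\HH^n$ let $B:\R^4\to\R^{2n}$ send $\zeta$ to the
$y$-part of $\xi\zeta$. Multiplication by a coordinate $\xi_l$ is $|\xi_l|$ times
an isometry of $\R^4$, so $\|B\|\le1$ and $\operatorname{tr}B^TB=2$. The
Laplacian of $\zeta\mapsto\psi(z+\xi\zeta)$ at $0$ is therefore
$$
\frac4{|y|^2+\de^2}-\frac{4|B^Ty|^2}{(|y|^2+\de^2)^2}
\ge\frac{4\de^2}{(|y|^2+\de^2)^2}.
$$
Hence $\psi$ is plurisubharmonic, and $\Hess\psi\ge\de^{-2}\,\mathrm{Id}$ where
$|y|\le\de$. Since $|W|=c|F|\de^{2n}$, we get from \eqref{e:negative} that
\begin{equation}\label{e:lower}
\int_\Omega(-u)^n\det\Hess\psi\ge c(\la/L)^n|F|.
\end{equation}

\emph{Integration by parts.}
We bound this integral as B{\l}ocki \cite{Bl} does in the complex case. For
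$1\le j\le n$ let $\Lambda_jh$ be the mixed discriminant of $\Hess h$, $j-1$
copies of $\Hess\psi$ and $n-j$ copies of $\Hess u$. The operator $\Lambda_j$ has
only second order terms. Its symmetric coefficient matrix $M$ is nonnegative
definite by (A1), because convex functions are plurisubharmonic. By (A2) the
operator is formally self-adjoint, and so $\Lambda_jh=\dive(M\nabla h)$.

Take $h=(-u)^j$. Then $\Lambda_jh\ge-j(-u)^{j-1}\Lambda_ju$ and $\Lambda_ju\ge0$.
On $\partial\Omega$ we have $h=0$ and $\nabla h=-|\nabla h|\nu$, where $\nu$ is
the outer normal. Green's formula gives
\begin{align*}
\int_\Omega(-u)^j\Lambda_j\psi
&=\int_\Omega\psi\,\Lambda_jh
+\int_{\partial\Omega}\psi\,|\nabla h|\,\langle M\nu,\nu\rangle\\
&\le CL\int_\Omega(-u)^{j-1}\Lambda_ju.
\end{align*}
Here $\Lambda_n\psi=\det\Hess\psi$, $\Lambda_ju=\Lambda_{j-1}\psi$ for $j\ge2$,
and $\Lambda_1u=f$. So the integral in \eqref{e:lower} is at most
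$CL^n\int_\Omega f$. Together with \eqref{e:mass} this proves \eqref{e:volume}.

\emph{Directions.}
We pass to $V(\cF)$ by rescaling, in the spirit of \cite{Ta}. Let $R=4/\de$, and
let $\cF'$ consist of the pairs $(a/(2R),b'/2)$, where $(a,b)\in\cF$ and
$|b'-b|\le\de$. Since $a/(2R)+tb'/2=(a+Rtb')/(2R)$, the family $\cF'$ is
$(\la/R)$-covered by $N$ balls of radius $\de/R$. When we apply \eqref{e:volume}
to $\cF'$ the powers of $R$ cancel, so $U(\cF')$ lies in an open set of measure
at most $C(\la^{-1}L^2)^nN\de^n$. But $U(\cF')$ contains $B(p/2,\de/8)$ for every
$p\in V(\cF)$, and for $\de$-separated points $p$ these balls are disjoint.
\end{proof}

The next lemma transfers this estimate to any finite dimensional normed space. It
is important that the dimension $r$ enters only as a linear factor in the radius.
The proof uses a random map of Johnson--Lindenstrauss type \cite{JL}.

\begin{lemma}\label{l:finite}
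Let $r\ge1$, $n\ge2$ and $\rho,\la\in(0,1]$, and let $Y$ be a normed space of
dimension at most $r$. Let $\cF\su Y\times Y$ consist of at most $M$ pairs
$(a,b)$ with $\|b\|\le2$, and suppose that $\cF$ is $\la$-covered by a union of
$N$ balls of radius $\rho$. Then each of $U(\cF)$ and $V(\cF)$ can be covered by
at most $C_n(\la^{-1}\log^2(2/\rho))^nN$ balls of radius
$$
\sigma=2r\sqrt n\,(3M/\rho)^{2/n}\rho.
$$
\end{lemma}

\begin{proof}
Let $F$ be a maximal subset of $U(\cF)$, or of $V(\cF)$, with mutual distances
greater than $\sigma$. It is enough to bound $\#F$. Since $\sigma\ge\rho$, we
have $\#F\le J:=3M/\rho$.

By John's theorem \cite{Jo} there is a Euclidean norm on $Y$ with
$\|y\|\le|y|\le\sqrt r\|y\|$. Let $G:Y\to\Rn$ have independent standard Gaussian
entries in an orthonormal basis. With probability at least $3/4$ its
Hilbert--Schmidt norm is at most $2\sqrt{nr}$. For fixed $y\ne0$ and $\tau>0$,
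the probability that $|Gy|\le\tau|y|$ is at most
$(2\pi)^{-n/2}(2\tau)^n\le\tau^n$. Take $\tau=J^{-2/n}$. As $F$ has fewer than
$J^2/2$ pairs, we can fix $G$ of norm at most $2\sqrt{nr}$ such that
$|G(y-y')|\ge\tau|y-y'|$ for all $y,y'\in F$.

The map $T=G/(4r\sqrt n)$ satisfies $|Ty|\le\|y\|/2$ on $Y$, and it sends the
points of $F$ to points at mutual distance at least $\rho/2$. Now apply
Lemma~\ref{l:euclid} to the pairs $(Ta,Tb)$ with $\de=\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cover}]
Let $P$ be the set of centres of the balls. We may assume that $\#P=N$ and that
$\cS$ is not empty. A ball of radius $\de$ meets a segment in length at most
$2\de$, so $2\de N\ge\la$. Thus $Z:=N/\de\le2N^2/\la$.

Fix $0<\eta<1/2$. We write $\alpha\lessapprox\beta$ if
$\alpha\le C\la^{-C}Z^{c\eta}\beta$, where $c$ is an absolute constant and $C$
depends only on $\eta$. Since $\eta$ is arbitrary, it is enough to prove the
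conclusion with some $K\lessapprox1$. The conclusion is trivial when $K\de\ge2$.
So we may assume that any specific quantity which is $\lessapprox\de$ is at
most~$1$. In particular we assume that $160N^\eta\de/\la\le1$, which gives
$q\ge8N^\eta$ in Notation~\ref{n:marked}.

\emph{Step 1: reduction to finitely many segments.}
For $\ell\in\cS$, a maximal $10\de$-separated subset of $\ell^{-1}(E)$ has at
least $q$ points. So we can make $\ell$ a marked segment, and then
$t_q-t_1\ge\la/4$. Label $\ell$ by
$(p_1,p_q,\lfloor t_1/\de\rfloor,\lfloor t_q/\de\rfloor)$.
If $\tilde\ell$ has the same label, then $\|\ell-\tilde\ell\|\le3\de$ at $t_1$
and at $t_q$. Hence the directions differ by at most $24\de/\la$, and
$\|\ell-\tilde\ell\|\le27\de/\la$ on $[0,1]$. Let $\cT$ contain one segment with
each label that occurs. Then $M:=\#\cT\le4Z^2$.

\emph{Step 2: the decomposition.}
Apply Lemma~\ref{l:group} to $\cT_1=\cT$ to get $\cC_1$ and $Q_1$, then to
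$\cT_2=\cT_1\setminus\cC_1$, and so on until no segment is left. The set $P$
stays the same throughout. By part (i) of that lemma,
\begin{equation}\label{e:overlap}
\sum_i\#Q_i\le NM^\eta\sum_i\frac{\#\cC_i}{\#\cT_i}
\le NM^\eta(1+\log M)\lessapprox N.
\end{equation}

\emph{Step 3: one group.}
Fix $\cC=\cC_i$ and $Q=Q_i$, and put $\theta_0=N^{-\eta/m}$. By
Lemma~\ref{l:group}(iii) and Lemma~\ref{l:subspace} there is a subspace $Y$ of
dimension at most $r=4H^2\lessapprox1$ such that every $p\in Q$ lies within
$\rho_0=50H^5\de\lessapprox\de$ of some point $p'\in Y$. Put
$$
\la_1=\theta_0\la/40,\qquad\rho=\rho_0/\la_1.
$$
Then $\de\le\rho\lessapprox\de$, and we may assume that $\rho\le1$.

Let $\ell(t)=a+tb$ belong to $\cC$. It has at least $\theta_0q/2\ge4$ marks in
$Q$. Let $p_j$ and $p_k$ be the first and the last of them, so that
$t_k-t_j\ge\theta_0\la/8$. Let $\ell'(t)=a'+tb'$ be the affine map into $Y$ with
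$\ell'(t_j)=p_j'$ and $\ell'(t_k)=p_k'$. At these two times
$\|\ell-\ell'\|\le2\rho_0$, so
\begin{equation}\label{e:close}
\|b-b'\|\le\frac{32\rho_0}{\theta_0\la}\le\rho,\qquad
\max_{[0,1]}\|\ell-\ell'\|\le\frac{34\rho_0}{\theta_0\la}\le\rho.
\end{equation}
In particular $\|b'\|\le2$. If $p_l\in Q$ is a mark of $\ell$, and $t\in[0,1]$ is
within $\de$ of $t_l$, then
$$
\|\ell'(t)-p_l'\|\le\frac{34\rho_0}{\theta_0\la}+2\de+\rho_0\le\rho.
$$
These $t$ form a set of measure at least $\de\theta_0q/2\ge\la_1$. Thus the pairs
$(a',b')$ are $\la_1$-covered by $\#Q$ balls of radius $\rho$ in $Y$.

Apply Lemma~\ref{l:finite} with $n=\lceil1/\eta\rceil\le m$. Since
$3M/\rho\le12Z^3$, the radius it gives is $\sigma\lessapprox\de$. Since
$\theta_0^{-n}\le N^\eta$ and $\log(2/\rho)\le\log(2Z)$, the number of balls is
$\lessapprox\#Q$. Identify each segment with its pair $(a,b)$. By \eqref{e:close}
we conclude that $U(\cC)$ and $V(\cC)$ can be covered by $\lessapprox\#Q$ balls
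of radius $\lessapprox\de$.

\emph{Step 4: conclusion.}
By Step 1, Step 3 and \eqref{e:overlap} there is $1\le K_0\lessapprox1$ such that
each of $U(\cS)=\cup\cS$ and $V(\cS)$ can be covered by $K_0N$ balls of radius
$K_0\de$. This proves the first statement.

Suppose that $b_1,\dots,b_k$ are directions of segments of $\cS$, with mutual
distances greater than $4K_0\de$. Choose at least $1/(6K_0\de)$ numbers
$s_j\in[1/2,1]$ with mutual distances at least $3K_0\de$. The points
$s_jb_i\in V(\cS)$ are more than $2K_0\de$ apart, as $\|s_jb_i\|=s_j$. So each
ball contains at most one of them, and $k\le6K_0^2\de N$. Taking $k$ maximal
proves the second statement with $K=6K_0^2$.
\end{proof}

Theorem~\ref{t:extension} extends at once to flat pieces of any dimension.

\begin{cor}
In a real normed space, the union of any family of convex sets has the same
Hausdorff dimension and the same packing dimension as the union of their affine
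hulls.
\end{cor}

\begin{proof}
Separating the positive and the negative coefficients of an affine combination,
we can write every point of the affine hull of a convex set as $(1+t)x-ty$, where
$x$ and $y$ belong to the set and $t\ge0$. So the point is in the set or on the
line of a segment contained in it, and Theorem~\ref{t:extension}(i) applies.
\end{proof}

\section{Concluding remarks}\label{examples}

Our first example explains why the segments had to be split into groups before
any linear map was applied.

\begin{example}\label{ex:linear}
Let $1/\de$ be a large integer, and consider in $\ell^\infty$ the segments
joining $0$ to the basis vectors $e_i$, $1\le i\le\de^{-4}$. About $\de^{-5}$
balls of radius $\de$ are needed to cover their union. Let $T$ be a linear map of
norm at most $1$ into a Hilbert space. Averaging $|T(\sum\pm e_i)|^2$ over the
signs gives $\sum|Te_i|^2\le1$. So all but $\de^{-2}$ of the segments are mapped
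into $B(0,\de)$, and $O(\de^{-3})$ balls of radius $\de$ cover the whole image.
\end{example}

In $\Rn$ one can keep the radius $\de$ in Theorem~\ref{t:cover} at the price of
using more balls. In infinite dimensions the radius has to grow.

\begin{example}
Let $e_0,e_1,\dots$ be orthonormal, let $\de\le\la$, and put $\tau=\de/(4\la)$.
Consider the unit segments from $0$ to $\sqrt{1-\tau^2}\,e_0+\tau e_i$, $i\ge1$.
Their initial parts of length $\la$ lie within $\de/2$ of the segment from $0$ to
$\la e_0$, so $O(\la/\de)$ balls of radius $\de$ cover these parts. But the far
endpoints form an infinite set with mutual distances $\sqrt2\,\tau$.
\end{example}

Theorem~\ref{t:extension} has no analogue for Assouad dimension, not even for
segments of comparable lengths in the plane.

\begin{example}
For $k\ge1$ and $k^2<j\le k^2+k$ consider the line
$$
y=4^{-j}x+r_k(j-k^2)/k,\qquad r_k=4^{-3k^2},
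$$
and its segment above $[1,2]$. This segment lies in the strip
$4^{-j}\le y\le3\cdot4^{-j}$. Hence, for $r<R$, the part of the union of the
segments inside a disc of radius $R$ can be covered by
$O((R/r)(1+\log(R/r)))$ discs of radius $r$. So this union has Assouad
dimension~$1$. The lines, however, are $(2r_k/k)$-dense in the square $[0,r_k]^2$
for every $k$, so their union has Assouad dimension $2$.
\end{example}

Finally, Theorem~\ref{t:cover} contains a sums-differences inequality with
exponent close to $1$. Let $0<\de\le1/2$, and let $G\su X\times X$ satisfy
$\|b\|\le1$ for all $(a,b)\in G$. Suppose that $\{a+tb:(a,b)\in G\}$ can be
covered by $N$ balls of radius $\de$ for every $t\in[0,1]\cap\de\mathbb Z$.
Apply the theorem to the segments $(t,a+tb)$ in $\R\oplus_\infty X$. It shows
that $\{b:(a,b)\in G\}$ can be covered by $KN$ balls of radius $K\de$, where
$K=C_\eps(N/\de)^\eps$. This is a metric counterpart of the arithmetic Kakeya
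conjecture of Katz and Tao \cite{KT}. That conjecture concerns exact coincidences
at a bounded number of values of $t$, and our argument does not prove it.
We also leave open whether $N^\eps$ can be replaced by a power of $\log N$ in
Theorem~\ref{t:cover}.

\begin{thebibliography}{99}

\bibitem{ADSW} A. Ai, Z. Dvir, S. Saraf and A. Wigderson,
Sylvester--Gallai type theorems for approximate collinearity,
\emph{Forum Math. Sigma} \textbf{2} (2014), e3.

\bibitem{Al1} S. Alesker,
Non-commutative linear algebra and plurisubharmonic functions of quaternionic
variables, \emph{Bull. Sci. Math.} \textbf{127} (2003), 1--35;
numbering as in arXiv:math/0104209.

\bibitem{Al2} S. Alesker,
Quaternionic Monge--Amp\`ere equations,
\emph{J. Geom. Anal.} \textbf{13} (2003), 205--238;
numbering as in arXiv:math/0208005.

\bibitem{Bl} Z. B{\l}ocki,
Estimates for the complex Monge--Amp\`ere operator,
\emph{Bull. Polish Acad. Sci. Math.} \textbf{41} (1993), 151--157.

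\bibitem{BF} R. E. G. Bushling and J. B. Fiedler,
Bounds on the dimension of lineal extensions, arXiv:2404.16315.

\bibitem{HK} B. R. Hunt and V. Yu. Kaloshin,
Regularity of embeddings of infinite-dimensional fractal sets into
finite-dimensional spaces, \emph{Nonlinearity} \textbf{12} (1999), 1263--1275.

\bibitem{Jo} F. John,
Extremum problems with inequalities as subsidiary conditions, in:
\emph{Studies and Essays Presented to R. Courant}, Interscience, New York, 1948,
187--204.

\bibitem{JL} W. B. Johnson and J. Lindenstrauss,
Extensions of Lipschitz mappings into a Hilbert space,
\emph{Contemp. Math.} \textbf{26} (1984), 189--206.

\bibitem{KT} N. H. Katz and T. Tao,
New bounds for Kakeya problems,
\emph{J. Anal. Math.} \textbf{87} (2002), 231--263.

\bibitem{Ke} T. Keleti,
Are lines much bigger than line segments?,
\emph{Proc. Amer. Math. Soc.} \textbf{144} (2016), 1535--1541.

\bibitem{KM} T. Keleti and A. M\'ath\'e,
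Equivalences between different forms of the Kakeya conjecture and duality of
Hausdorff and packing dimensions for additive complements, arXiv:2203.15731.

\bibitem{OA} OpenAI,
Local smoothing for the Euclidean wave equation, preprint, October 25, 2026.

\bibitem{Ta} T. Tao,
The Bochner--Riesz conjecture implies the restriction conjecture,
\emph{Duke Math. J.} \textbf{96} (1999), 363--375.

\bibitem{WZ} H. Wang and J. Zahl,
Volume estimates for unions of convex sets, and the Kakeya set conjecture in
three dimensions, arXiv:2502.17655.

\bibitem{Wa} X. Wang,
OpenAI's proof of the local smoothing conjecture: A harmonic analytic
perspective, arXiv:2611.30274.

\end{thebibliography}

\end{document}
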